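\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,stmaryrd,esint,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\VV}{\mathrm{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cn}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1 :}}

\title{Helmholtz decompositions and analytic Stokes semigroups\\ without maximal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
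\maketitle

\begin{abstract}
This article shows that maximal regularity for the Stokes system does not follow from the Helmholtz decomposition and the resolvent estimates. In every dimension $n\geqslant3$ we construct a uniformly smooth domain on which, for all $p\in(1,+\infty)$, the Helmholtz decomposition of $\LL^p$ holds and the no-slip Stokes semigroup is bounded and analytic on $\LL^p_\sigma$, while global-in-time maximal regularity fails for every $p\neq2$. On a bounded domain that is smooth except at one point, the failure occurs on every time interval. The Kalton--Lancien phenomenon is thus exhibited by a differential operator with constant coefficients.

The domains are networks of long pipes. The same method gives a uniformly smooth domain on which the Stokes semigroup acts on $\LL^p_\sigma$ only for $p=2$, and it disproves Xie's conjecture on a domain-independent Agmon inequality for the Stokes operator.
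\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations and interests}

\subsubsection{From the Helmholtz decomposition to global-in-time maximal regularity}

The $\LL^p$-theory of the Stokes system on a domain $\Omega\subset\R^n$,
\begin{align*}
\partial_tu-\Delta u+\nabla\pi=f,\qquad \dv u=0,\qquad u_{|\partial\Omega}=0,\qquad u(0)=0,
\end{align*}
is usually built in three stages. One proves the Helmholtz decomposition of $\LL^p(\Omega)$. One then proves resolvent estimates, so that the Stokes operator $A_p$ gives rise to a bounded analytic semigroup on $\LL^p_\sigma(\Omega)$. Finally one proves $\LL^q$\emph{-maximal regularity on} $(0,T)$, that is,
\begin{align}\label{eq:MR}
\lVert(\partial_tu,A_pu)\rVert_{\LL^q((0,T),\LL^p_\sigma)}\leqslant C\lVert f\rVert_{\LL^q((0,T),\LL^p_\sigma)}.
\end{align}
Global existence results for nonlinear problems need \eqref{eq:MR} with $T=+\infty$.

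Gaudin \cite{Gau} carries out this program on the half-space with Hodge boundary conditions, in homogeneous Sobolev and Besov spaces. For the no-slip condition, \eqref{eq:MR} holds with $T=+\infty$ on smooth bounded and exterior domains \cite{GS} and on bounded $\mathrm{C}^1$ domains \cite{Lia}. For a range of $p$ it also holds on bounded Lipschitz domains, see \cite{She,KW17}, and \cite{She26} for recent progress on the resolvent. Geissert, Heck, Hieber and Sawada \cite{GHHS} proved that on every uniformly $\mathrm{C}^3$ domain the Helmholtz decomposition alone implies \eqref{eq:MR} for finite $T$, with a constant depending on $T$. See also \cite{KT} for the functional calculus on such domains. It is natural to ask whether the first two stages always imply the third one.

For abstract generators on $\LL^p$ this is a question of Brezis, which Kalton and Lancien \cite{KL} answered in the negative. Fackler \cite{Fac13,Fac14} gave explicit counterexamples, and showed that maximal regularity does not extrapolate from $\LL^2$ even if the semigroup is bounded and analytic on every $\LL^p$. These examples are multipliers with respect to conditional Schauder bases. For elliptic operators, kernel or off-diagonal bounds usually exclude such behavior \cite{HP,BK}, and we know of no earlier example coming from a boundary value problem. Our main result is that the Stokes operator is one.

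\begin{theorem}[see Section \ref{sec:main}]\label{thm:main}
Let $n\geqslant3$. There are a domain $\Omega_\infty\subset\R^n$ with uniformly smooth boundary, and a bounded domain $\Omega_b\subset\R^n$ whose boundary is smooth outside one point, such that the following holds on both of them, for all $p\in(1,+\infty)$.
\begin{enumerate}
\item The Helmholtz decomposition $\LL^p(\Omega,\mathbb{C}^n)=\LL^p_\sigma(\Omega)\oplus\mathrm{G}^p(\Omega)$ holds.
\item The Stokes semigroup extends to a bounded analytic $\mathrm{C}_0$-semigroup $(e^{-tA_p})_{t\geqslant0}$ on $\LL^p_\sigma(\Omega)$.
\item If $p\neq2$, the set $\{\lambda(\lambda+A_p)^{-1}\}_{\lambda>0}$ is not $\mathcal{R}$-bounded, and \eqref{eq:MR} fails for $T=+\infty$ and every $q\in(1,+\infty)$.
\end{enumerate}
On $\Omega_b$, for $p\neq 2$, the estimate \eqref{eq:MR} also fails for every finite $T>0$.
\end{theorem}

In particular, the theorem of \cite{GHHS} has no global-in-time version, even if one adds the assumption that the semigroup is bounded and analytic. The Da Prato--Grisvard theory used in \cite{DHMT,Gau} rests on resolvent bounds, whereas \eqref{eq:MR} requires their $\mathcal R$-boundedness. Theorem \ref{thm:main} shows that this difference is real for the Stokes system.

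\subsubsection{What remains true on a general domain}

The Helmholtz decomposition can fail on smooth unbounded domains \cite{Bog}. For this reason Farwig, Kozono and Sohr \cite{FKS} replaced $\LL^p$ by $\LL^2\cap\LL^p$ or $\LL^2+\LL^p$, and obtained a theory valid on all uniformly smooth domains. It was later found that the Stokes semigroup is analytic on $\LL^p_\sigma$ for some domains where the decomposition fails \cite{BGMST}. This leaves open the possibility that the semigroup exists on $\LL^p_\sigma$ for every uniformly smooth domain. We show that it does not.

\begin{theorem}[see Section \ref{sec:nosg}]\label{thm:nosg}
Let $n\geqslant3$. There is a uniformly smooth domain $\Omega\subset\R^n$ such that, for all $p\in[1,+\infty]\setminus\{2\}$ and all $\lambda>0$,
\begin{align*}
\sup\big\{\lVert(\lambda+A)^{-1}f\rVert_{\LL^p}\ :\ f\in\mathrm{C}^\infty_{c,\sigma}(\Omega),\ \lVert f\rVert_{\LL^p}\leqslant1\big\}=+\infty.
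\end{align*}
In particular, the Stokes semigroup does not extend to a $\mathrm{C}_0$-semigroup on $\LL^p_\sigma(\Omega)$ for any $p\neq2$.
\end{theorem}

Another approach to general domains goes through estimates with universal constants. Xie \cite{Xie91} proved that $\lVert u\rVert^2_{\LL^\infty}\leqslant\frac1{2\pi}\lVert\nabla u\rVert_{\LL^2}\lVert\Delta u\rVert_{\LL^2}$ for the Dirichlet Laplacian on any domain of $\R^3$. He conjectured the same inequality for the Stokes operator, with constant $\frac1{3\pi}$ \cite{Xie92}. Heywood \cite{Hey} discusses its role in the regularity theory of the Navier--Stokes equations. The conjecture is false with any constant.

\begin{theorem}[see Section \ref{sec:xie}]\label{thm:xie}
There is no constant $C$ such that $\lVert u\rVert_{\LL^\infty}^2\leqslant C\lVert\nabla u\rVert_{\LL^2}\lVert Au\rVert_{\LL^2}$ for all smooth bounded domains $\Omega\subset\R^3$ and all $u\in\mathrm{D}(A)$.
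\end{theorem}

\subsubsection{Strategy}

In a network of long pipes, the pressure transmits fluxes over arbitrary distances, so that off-diagonal decay is lost. In Section \ref{sec:networks} we show that the fluxes are the only obstruction, and that they obey the laws of an electrical circuit. Both ideas have a long history: see \cite{LS} and \cite[Chapter VI]{Gal} for Saint-Venant estimates in pipes, and \cite{PP} for equations on the graph of a tube structure. What we need here are $\LL^p$ bounds that are uniform in the spectral parameter and in the complexity of the network.

In Section \ref{sec:circuit} we design a circuit whose resolvent is uniformly bounded, but sends, at $M$ different frequencies, $M$ disjointly supported forces to $M$ Rademacher functions living on a common set. The mismatch between $\ell^p$ and $\ell^2$ is the mechanism of \cite{KL,Fac13,Fac14}. The new point is that a viscous fluid between rigid walls can realize it. Section \ref{sec:proofs} assembles the proofs. Our domains have many handles, and the results say nothing new about Lipschitz domains.

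\subsection{Notations and review of known results}

Throughout, $n\geqslant3$, functions are complex valued, and $u\cdot v$ is bilinear. The implicit constants in $\lesssim$ and $\sim$ depend only on $n$ and on the displayed indices. We write $B_a$ for the ball of radius $a$ in $\R^{n-1}$ centered at $0$. A domain is \emph{uniformly smooth} if, in balls of a fixed radius centered on the boundary, it is the epigraph of a function with uniformly bounded derivatives of each order.

We will often use that complex numbers $z_i$ lying in a common closed quadrant satisfy
\begin{align}\label{eq:quadrant}
\Big|\sum z_i\Big|\geqslant2^{-1/2}\sum|z_i|.
\end{align}

\subsubsection{The Stokes operator}

Let $\mathrm{C}^\infty_{c,\sigma}(\Omega)$ be the space of solenoidal test fields, and let $\LL^p_\sigma(\Omega)$ and $\VV(\Omega)$ be its closures in $\LL^p$ and $\mathrm{H}^1$. Let $\mathrm{G}^p(\Omega)$ be the space of gradients that belong to $\LL^p$. We denote by $\PP$ the orthogonal projection onto $\LL^2_\sigma$, and by $A$ the self-adjoint operator on $\LL^2_\sigma$ associated with the Dirichlet integral on $\VV(\Omega)$.

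For $\operatorname{Re}\lambda\geqslant0$, $\lambda\neq0$, we set $R(\lambda):=(\lambda+A)^{-1}\PP$. Thus $u=R(\lambda)f$ is the unique element of $\VV(\Omega)$ such that
\begin{align}\label{eq:weak}
\mathfrak{a}_\lambda(u,v):=\int_\Omega\lambda u\cdot v+\nabla u:\nabla v=\int_\Omega f\cdot v,\qquad v\in\VV(\Omega).
\end{align}
The operator $R(\lambda)$ is symmetric for the bilinear pairing. By \eqref{eq:quadrant},
\begin{align}\label{eq:energy}
|\lambda|\lVert u\rVert_{\LL^2}^2+\lVert\nabla u\rVert_{\LL^2}^2\leqslant2|\lambda|^{-1}\lVert f\rVert_{\LL^2}^2.
\end{align}

\subsubsection{Results used without proof}

\begin{enumerate}[label=(F\arabic*)]
\item\label{F:bog} (\cite[Chapter III]{Gal}, \cite[Chapter II]{Soh}.) Let $O$ be a bounded Lipschitz domain. There is a linear right inverse $\mathcal{B}$ of the divergence, acting on functions with mean zero, which is bounded from $\LL^r$ to $\mathrm{W}^{1,r}_0$ and from $\mathrm{W}^{1,r}_0$ to $\mathrm{W}^{2,r}_0$ for all $1<r<+\infty$. Moreover $\VV(O)=\{u\in\mathrm{H}^1_0:\dv u=0\}$, and $\lVert\pi\rVert_{\LL^2/\mathbb{C}}\lesssim_O\lVert\nabla\pi\rVert_{\mathrm{H}^{-1}}$.
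\item\label{F:smooth} (\cite{FS}.) Let $O$ be smooth and bounded, and $1<r<+\infty$. Then $\PP$ maps $\LL^2\cap\LL^r$ into $\LL^r_\sigma(O)$. If $r\geqslant2$ and $F\in\LL^r$, then $v=R(\lambda)F$ and its pressure $\pi$ satisfy
\begin{align*}
(1+|\lambda|)\lVert v\rVert_{\LL^r}+\lVert\nabla^2v\rVert_{\LL^r}+\lVert\nabla\pi\rVert_{\LL^r}\lesssim_{O,r}\lVert F\rVert_{\LL^r},\qquad\operatorname{Re}\lambda\geqslant0.
\end{align*}
\item\label{F:weis} (\cite{Wei,KW04,Dor}.) Let $-A_p$ generate a bounded analytic semigroup on a closed subspace of $\LL^p$, $1<p<+\infty$, and let $1<q<+\infty$. If $A_p$ has $\LL^q$-maximal regularity on $(0,+\infty)$, then $\{\lambda(\lambda+A_p)^{-1}\}_{\lambda>0}$ is $\mathcal{R}$-bounded. If it has $\LL^q$-maximal regularity on some bounded interval, then $1+A_p$ has it on $(0,+\infty)$, so that $\{\lambda(\lambda+A_p)^{-1}\}_{\lambda\geqslant2}$ is $\mathcal{R}$-bounded. Here $\mathcal{R}$-boundedness of a set of operators means that all its finite subfamilies satisfy
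\begin{align}\label{eq:square}
\Big\lVert\Big(\sum|T_jf_j|^2\Big)^{1/2}\Big\rVert_{\LL^p}\leqslant C\Big\lVert\Big(\sum|f_j|^2\Big)^{1/2}\Big\rVert_{\LL^p}.
\end{align}
\item\label{F:paley} (\cite{Pal}.) Let $\mathsf{E}_j$ be the conditional expectation on the dyadic intervals of length $2^{-j}$ in $[0,1)$, and $\mathsf{D}_j:=\mathsf{E}_j-\mathsf{E}_{j-1}$. For $1<p<+\infty$, the norm of $\sum c_j\mathsf{D}_j$ on $\LL^p(0,1)$ is at most $C_p\sup|c_j|$.
\end{enumerate}

\section{The Stokes resolvent in pipe networks}\label{sec:networks}

\subsection{Networks and flux carriers}

We fix five bounded Lipschitz domains, the \emph{standard parts}: the straight part $B_1\times(0,1)$, a cap contained in it, a right-angled elbow, a tee, and a reducer. The cap has one flat circular \emph{mouth}, the tee has three, and the other parts have two. Mouths are orthogonal to coordinate axes and centered at integer points. They have radius $1$, except that the two coaxial mouths of the reducer have radii $1$ and $2$. Next to a mouth of radius $a$, a part coincides with a circular cylinder of length $a/4$, called a \emph{collar}. The collars of a part are disjoint. The rest of the boundary, the \emph{wall}, is smooth.

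A \emph{cell} $\omega$ is the image of a standard part under a similarity of ratio $\rho_\omega\in2^{\mathbb{Z}}$. A \emph{network} is a domain made of finitely many disjoint cells and their mouths, such that each mouth is shared by exactly two cells and the closures of two cells meet only along a common mouth. It is a smooth bounded domain. We denote by $d(\omega,\omega')$ the distance in the adjacency graph of the cells. A network is $J$\emph{-sparse} if every path joining two different non-straight cells contains at least $J$ straight cells.

Let $\operatorname{Re}\lambda\geqslant0$. For $u\in\VV(\Omega)$, let $F_\gamma(u)$ be the flux of $u$ through the mouth $\gamma$. We set
\begin{gather*}
\tau_\omega:=|\lambda|+\rho_\omega^{-2},\qquad \mathcal{E}_\omega(u):=\int_\omega|\lambda||u|^2+|\nabla u|^2,\\
\mm(\omega):=\Big(\frac{\mathcal{E}_\omega(u)}{|\omega|\tau_\omega}\Big)^{1/2},\qquad
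\qq(\omega):=\rho_\omega^{1-n}\sum_{\gamma\subset\partial\omega}|F_\gamma(u)|,\qquad
\ff(\omega):=\Big(\fint_\omega|f|^2\Big)^{1/2}.
\end{gather*}
Since $u$ vanishes on the walls, Poincar\'e's inequality gives $\tau_\omega\lVert u\rVert^2_{\LL^2(\omega)}\lesssim\mathcal{E}_\omega(u)$. For a nonnegative function $h$ on the cells we write $\cn{h}_p:=(\sum_\omega|\omega|h(\omega)^p)^{1/p}$.

We now recall the parallel flows in a straight pipe. Let $\psi_a\in\mathrm{H}^1_0(B_a)$ solve $(\lambda-\Delta)\psi_a=1$, and set
\begin{align*}
y_a=y_a(\lambda):=\fint_{B_a}\psi_a,\qquad \varphi_a:=\frac{\psi_a}{|B_a|y_a},\qquad\text{so that }\int_{B_a}\varphi_a=1.
\end{align*}
An expansion in Dirichlet eigenfunctions gives $y_a=\sum_ic_i(\lambda+\mu_ia^{-2})^{-1}$, where $c_i\geqslant0$, $c_1>0$, $\sum c_i=1$ and $\mu_i\geqslant\mu_1>0$. Hence all the numbers $y_a$ lie in one closed quadrant, determined by the sign of $\operatorname{Im}\lambda$, and
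\begin{align}\label{eq:y}
|y_a|\sim(|\lambda|+a^{-2})^{-1}.
\end{align}
Testing the equation with $\overline{\psi_a}$ and using \eqref{eq:quadrant}, \eqref{eq:y} and Poincar\'e's inequality, we get
\begin{align}\label{eq:phi}
\fint_{B_a}|\varphi_a|^2\lesssim|B_a|^{-2},\qquad\fint_{B_a}|\nabla\varphi_a|^2\lesssim(|\lambda|+a^{-2})|B_a|^{-2}.
\end{align}

\begin{lemma}\label{lem:carrier}
Let fluxes be prescribed on the mouths of a network, with zero total outflow from each cell, and let $\qq$ be defined from them as above. There is $\Psi\in\VV(\Omega)$ with these fluxes such that $\mathcal{E}_\omega(\Psi)\lesssim|\omega|\tau_\omega\qq(\omega)^2$ for every cell. In a straight cell of radius $a$, with unit axial vector $\xi$ and flux $F$ in the direction $\xi$, one has $\Psi=F\varphi_a\xi$.
\end{lemma}

\begin{proof}
The last formula defines $\Psi$ in the straight cells. Let $\omega$ be another cell. In the collar of each mouth $\gamma$, of radius $a$, take the field $\chi F_\gamma\varphi_a\xi$, where $\chi$ depends on the axial variable only, equals $1$ at the mouth and vanishes near the inner end. The sum of these fields has a divergence of mean zero on $\omega$, with $\LL^2$ norm $\lesssim\rho_\omega^{-1}|\omega|^{1/2}\qq(\omega)$ by \eqref{eq:phi}. We remove this divergence with an element of $\mathrm{H}^1_0(\omega)$, using \ref{F:bog} and scaling. The traces match on the mouths, and the bound follows from \eqref{eq:phi}.
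\end{proof}

\subsection{The fluxes control the solution}

\begin{proposition}\label{prop:SV}
There are constants $J$ and $C_0$, depending only on $n$, with the following property. If $\Omega$ is a $J$-sparse network, $\operatorname{Re}\lambda\geqslant0$, $\lambda\neq0$, $2\leqslant p<+\infty$ and $u=R(\lambda)f$, then
\begin{align*}
\cn{\mm}_p\leqslant C_0\big(\cn{\qq}_p+|\lambda|^{-1}\lVert f\rVert_{\LL^p}\big).
\end{align*}
\end{proposition}

\begin{proof}
\step{1} A weighted energy estimate. Let $\Psi$ be given by Lemma \ref{lem:carrier} for the fluxes of $u$. Then $w:=u-\Psi$ has zero flux through every cross-section of every collar.

Fix a cell $\omega_0$ and $\varepsilon\in(0,1)$, and put $W_\omega:=e^{-\varepsilon d(\omega,\omega_0)}$. For each mouth choose one of the two adjacent collars. Let $W$ be a smooth function that equals $W_\omega$ in $\omega$ outside the chosen collars. In a chosen collar $\Gamma\subset\omega$ we let it depend on the axial variable only, with $|\nabla W|\lesssim\varepsilon W_\omega/\rho_\omega$. Since $w$ has zero flux, $\nabla W\cdot\overline{w}$ has mean zero on $\Gamma$. By \ref{F:bog} it is the divergence of some $b_\Gamma\in\mathrm{H}^1_0(\Gamma)$ with $\mathcal{E}_\omega(b_\Gamma)\lesssim\varepsilon^2W_\omega^2\mathcal{E}_\omega(w)$.

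The field $v:=W\overline{w}-\sum b_\Gamma$ belongs to $\VV(\Omega)$ and satisfies $\mathcal{E}_\omega(v)\lesssim W_\omega^2\mathcal{E}_\omega(w)$. Moreover
\begin{align*}
\Big|\mathfrak{a}_\lambda(w,v)-\int W\big(\lambda|w|^2+|\nabla w|^2\big)\Big|\lesssim\varepsilon\sum_\omega W_\omega\mathcal{E}_\omega(w).
\end{align*}
We fix $\varepsilon=\varepsilon(n)$ so small that, by \eqref{eq:quadrant}, $|\mathfrak{a}_\lambda(w,v)|\gtrsim\sum W_\omega\mathcal{E}_\omega(w)$. On the other hand, \eqref{eq:weak} gives
\begin{align*}
|\mathfrak{a}_\lambda(w,v)|=\Big|\int f\cdot v-\mathfrak{a}_\lambda(\Psi,v)\Big|\lesssim\sum_\omega W_\omega\big(|\omega|\tau_\omega\big)^{1/2}h(\omega)\,\mathcal{E}_\omega(w)^{1/2},\qquad h:=\qq+|\lambda|^{-1}\ff.
\end{align*}
By the Cauchy--Schwarz inequality, and after adding back $\Psi$ in the cell $\omega_0$,
\begin{align}\label{eq:decay}
\mm(\omega_0)^2\lesssim\sum_\omega e^{-\varepsilon d(\omega,\omega_0)}\frac{|\omega|\tau_\omega}{|\omega_0|\tau_{\omega_0}}\,h(\omega)^2.
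\end{align}

\step{2} Summation. A shortest path of length $d$ meets at most $1+d/J$ non-straight cells. The scale changes only at reducers, by a factor $2$, and paths branch only at tees. We may therefore choose $J=J(n)$ so that the quotient in \eqref{eq:decay}, the quotient $|\omega_0|/|\omega|$, and the number of cells at distance $d$ from a given cell are all $\lesssim e^{\varepsilon d/4}$, with $d=d(\omega,\omega_0)$ in the first two cases.

Then $\mm^2$ is dominated by the image of $h^2$ under the kernel $e^{-3\varepsilon d(\omega,\omega_0)/4}$. This kernel is bounded on $\ell^\infty$ and on $\ell^1$ with weights $|\omega|$. Hence it is bounded on the weighted space $\ell^{p/2}$, uniformly in $p\geqslant 2$. We conclude since $\cn{\ff}_p\leqslant\lVert f\rVert_{\LL^p}$.
\end{proof}

From now on $J$ is fixed. Local regularity allows one to pass from $\mm$ to $u$. We show in Appendix \ref{app} that, under the same assumptions,
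\begin{align}\label{eq:local}
\lVert u\rVert_{\LL^p(\Omega)}\lesssim_p\cn{\mm}_p+|\lambda|^{-1}\lVert f\rVert_{\LL^p(\Omega)}.
\end{align}

\subsection{Networks modelled on a graph}

A \emph{circuit} $G$ is a finite connected oriented graph with a marked vertex. Multiple edges are allowed, but no edge joins a vertex to itself. Each edge $e$ carries a radius $a_e\in\{1,2,4,\dots\}$ and a dyadic rational length $\ell_e>0$. We write $\nu_e:=\ell_e|B_{a_e}|$ and $\lVert g\rVert_{p,\nu}:=(\sum_e\nu_e|g_e|^p)^{1/p}$.

The letter $K$ denotes constants that depend only on $n$ and $G$. They never depend on $p\geqslant2$, on $\lambda$, or on the parameter $L$ introduced next.

\subsubsection{Blocks and chains}

Let $\Lambda=\Lambda(G)$ be a large power of $2$, and let $L$ be a large power of $2$. We realize $G$ as a $J$-sparse network $\mathcal{N}(G,L)$, called a \emph{block}.

To the $i$-th vertex corresponds a \emph{header}. It is a pipe of radius $1$, capped at both ends, whose axis lies on the line $\{x_2=i\Lambda,\ x_3=\dots=x_n=0\}$. The marked vertex has $i=0$.

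To the $k$-th edge $e$ corresponds an \emph{arch}, whose axis lies in the plane $\{x_1=k\Lambda,\ x_4=\dots=x_n=0\}$. The arch leaves the header of the initial vertex through a tee, in the direction $x_3$. It widens to the radius $a_e$ through reducers, and runs straight over a length $\ell_eL/2$. It then crosses over by means of two elbows, and comes down symmetrically to the header of the final vertex. We insert $J$ straight cells before and after each non-straight cell.

The two straight runs of length $\ell_eL/2$ are the \emph{legs} of $e$. Their total volume is $\nu_eL$, and $\xi$ denotes their unit axial vector, oriented along $e$. The other cells of the block are called \emph{short}. There are at most $K$ of them, and their scales lie in $[1,K]$.

Consider now circuits $G_M$, lengths $L_M$, and nonincreasing scales $\theta_M\in2^{\mathbb{Z}}$, for $M\geqslant1$. We place the blocks $\theta_M\mathcal{N}(G_M,L_M)$ in consecutive disjoint slabs orthogonal to the $x_1$-axis, with their marked headers on this axis. We join each marked header to the next one by a coaxial pipe, removing the two caps. This pipe starts with $2J+1$ straight cells, contains well separated reducers if $\theta_{M+1}<\theta_M$, and has length $\lesssim\theta_M$. The resulting domain $\Omega$ is called a \emph{chain}.
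\begin{itemize}
\item If $\theta_M=1$ for all $M$, then $\Omega$ is uniformly smooth.
\item If $\theta_M\operatorname{diam}\mathcal{N}(G_M,L_M)\leqslant2^{-M}$ for all $M$, then $\Omega$ is bounded, and its boundary is smooth outside one point.
\end{itemize}
Closing the connecting pipe after the $N$-th block by a cap gives $J$-sparse networks $\Omega^N$ that increase to $\Omega$. In $\Omega$ and in $\Omega^N$, the flux of a field of $\VV$ through a connecting pipe is zero, because this pipe cuts off a bounded piece of the domain.

\subsubsection{The circuit law}

Let $\mathcal{Z}_G$ be the space of all $U=(U_e)$ such that the fluxes $|B_{a_e}|U_e$ are balanced at every vertex. Given $g=(g_e)$, we define $T_G(\lambda)g$ as the element $U\in\mathcal{Z}_G$ such that
\begin{align}\label{eq:circuit}
\sum_e\nu_e\Big(\frac{U_e}{y_{a_e}}-g_e\Big)U'_e=0\qquad\text{for all }U'\in\mathcal{Z}_G.
\end{align}
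Taking $U'=\overline{U}$ and using \eqref{eq:quadrant} and \eqref{eq:y}, we see that $T_G(\lambda)$ is well defined, with norm at most $K/(1+|\lambda|)$. A function on the edges that annihilates all balanced fluxes is a difference of potentials. Hence \eqref{eq:circuit} means that
\begin{align}\label{eq:ohm}
U_e=y_{a_e}\big(g_e-\delta_e/\ell_e\big),
\end{align}
where $\delta_e$ is the increment along $e$ of a function on the vertices.

\begin{lemma}\label{lem:law}
Let $\mathcal{N}(G,L)$ be a block of scale $1$ in a chain $\Omega$ or in some $\Omega^N$. Let $\operatorname{Re}\lambda\geqslant0$, $\lambda\neq0$, and $u=R(\lambda)f$. Let $U_e$ be the mean of $u\cdot\xi$ over a cross-section of a leg of $e$, and set
\begin{align*}
g_e:=\frac1{\ell_eL}\int_{\text{legs of }e}\varphi_{a_e}\,f\cdot\xi.
\end{align*}
Then $U\in\mathcal{Z}_G$, and
\begin{align}\label{eq:law}
|U-T_G(\lambda)g|\leqslant\frac KL\max_{\omega\text{ short}}\Big(\mm(\omega)+\frac{\ff(\omega)}{1+|\lambda|}\Big).
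\end{align}
In particular, if $\lambda>0$ and $|f|\lesssim1$ is supported in the legs of the block, then
\begin{align}\label{eq:law2}
|U-T_G(\lambda)g|\leqslant K(\lambda L)^{-1/2}.
\end{align}
\end{lemma}

\begin{proof}
The flux of $u$ is constant along each arch and vanishes in the connecting pipes. So $U$ does not depend on the cross-section, and $U\in\mathcal{Z}_G$.

Let $U'\in\mathcal{Z}_G$. The fluxes $|B_{a_e}|U'_e$ along the arches extend to balanced fluxes on the headers, which are bounded by $K|U'|$ and vanish outside the block. Let $\Psi$ be their carrier from Lemma \ref{lem:carrier}. On a leg, $\Psi$ does not depend on the axial variable, and $(\lambda-\Delta)\varphi_{a_e}=(|B_{a_e}|y_{a_e})^{-1}$ on each cross-section. Therefore
\begin{align*}
\int_{\text{legs of }e}\lambda u\cdot\Psi+\nabla u:\nabla\Psi=L\nu_e\frac{U_eU_e'}{y_{a_e}},\qquad\int_{\text{legs of }e}f\cdot\Psi=L\nu_eg_eU'_e.
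\end{align*}
By Lemma \ref{lem:carrier}, a short cell contributes at most $K|U'|\big((1+|\lambda|)\mm(\omega)+\ff(\omega)\big)$ to \eqref{eq:weak} with $v=\Psi$. Thus $U$ solves \eqref{eq:circuit} with $g$ replaced by $g+\tilde g$, where
\begin{align*}
|\tilde g|\leqslant KL^{-1}\max_{\omega\text{ short}}\big((1+|\lambda|)\mm(\omega)+\ff(\omega)\big).
\end{align*}
The bound on $T_G(\lambda)$ gives \eqref{eq:law}. Under the last assumptions, $\ff=0$ on the short cells, and \eqref{eq:energy} gives $\mm\leqslant K(L/\lambda)^{1/2}$ there. This proves \eqref{eq:law2}.
\end{proof}

\section{A dyadic circuit}\label{sec:circuit}

Fix $M\geqslant1$, and put $r_j:=4^{-j}$ and $S:=2^M|B_{2^M}|$. The vertices of $G_M$ are the dyadic intervals $I\subset[0,1)$ of generations $0,\dots,M$, together with one marked vertex $o$. A \emph{bundle} attached to $I$ is a family of identical parallel edges with total cross-section $\sum|B_{a_e}|=|I|S$. The edges of $G_M$ are the following.
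\begin{itemize}
\item For each $I$ of generation $j\geqslant1$, two bundles attached to $I$ go from the parent of $I$ to $I$. The \emph{wide} one has $a_e=2^j$ and $\ell_e=1$. The \emph{narrow} one has $a_e=1$ and $\ell_e=r_j$.
\item For each $I$ of generation $M$, a \emph{bottom} bundle attached to $I$ goes from $I$ to $o$. It has $a_e=2^M$ and $\ell_e=1$.
\end{itemize}
The choice of $S$ makes the number of edges in each bundle an integer.

Let $\epsilon_j$ be the $j$-th Rademacher function, so that $\epsilon_j=\pm1$ and $\mathsf{D}_j\epsilon_j=\epsilon_j$. Let $g^{(j)}$ equal $\epsilon_j(I)$ on the wide bundle of each $I$ of generation $j$, and $0$ on all other edges.

\begin{proposition}\label{prop:circuit}
The following bounds hold with constants independent of $M$.
\begin{enumerate}
\item For $1<p<+\infty$ and $\operatorname{Re}\lambda\geqslant0$, $\lambda\neq0$, one has $\lVert\lambda T_{G_M}(\lambda)g\rVert_{p,\nu}\lesssim_p\lVert g\rVert_{p,\nu}$.
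\item There is $c_0>0$ such that $|r_jT_{G_M}(r_j)g^{(j)}|\geqslant c_0$ on every bottom edge, for $1\leqslant j\leqslant M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $t:=|\lambda|$, $U:=T_{G_M}(\lambda)g$, and let $\lVert\cdot\rVert$ be the norm of $\LL^p(0,1)$.

\step{1} Solution of the circuit. If $g$ has mean zero on each bundle, then $U_e=y_{a_e}g_e$ is balanced and solves \eqref{eq:ohm} with $\delta=0$. In that case (i) follows from \eqref{eq:y}. Averaging over bundles is a contraction, so we may assume that $g$ is constant on each bundle. By \eqref{eq:ohm}, so is $U$.

We regard the values of $U$ on the wide and narrow bundles of generation $j$ as $\mathsf{E}_j$-measurable functions $w_j$ and $v_j$ on $[0,1)$. Its values on the bottom bundles form an $\mathsf{E}_M$-measurable function $b$. Similarly, $g$ gives functions $g_j^w,g_j^v,g^b$, and $\delta$ gives functions $\delta_j,\delta^b$. Then
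\begin{align}\label{eq:norm}
S^{-1}\lVert U\rVert_{p,\nu}^p=\lVert b\rVert^p+\sum_j\lVert w_j\rVert^p+\sum_jr_j\lVert v_j\rVert^p,
\end{align}
and likewise for $g$. With $\alpha_j:=y_{2^j}$ and $\beta_j:=y_1/r_j$, the law \eqref{eq:ohm} reads
\begin{align*}
w_j=\alpha_j(g^w_j-\delta_j),\qquad v_j=\beta_j(r_jg^v_j-\delta_j),\qquad b=\alpha_M(g^b-\delta^b).
\end{align*}
The balance of fluxes gives $w_j+v_j=\mathsf{E}_jb$ and $\mathsf{E}_0b=0$. Hence
\begin{align*}
\delta_j=h_j-z_j\mathsf{E}_jb,\qquad z_j:=\frac1{\alpha_j+\beta_j},\qquad h_j:=z_j(\alpha_jg^w_j+\beta_jr_jg^v_j).
\end{align*}
The function $\delta^b+\sum_j\delta_j$ is constant, being the difference of the potentials at $o$ and at the root $[0,1)$. Applying $\mathsf{D}_m$ to it, for $1\leqslant m\leqslant M$, we obtain
\begin{align}\label{eq:haar}
Z_m\mathsf{D}_mb=\mathsf{D}_m\Big(g^b+\sum_{j\geqslant m}h_j\Big),\qquad Z_m:=\frac1{\alpha_M}+\sum_{j=m}^Mz_j.
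\end{align}

\step{2} Size of the coefficients. By \eqref{eq:y},
\begin{align*}
|\alpha_j|\sim\frac1{t+r_j}\leqslant\frac1{r_j(1+t)}\sim|\beta_j|.
\end{align*}
The numbers $\alpha_j,\beta_j$ lie in one quadrant, and the numbers $z_j,1/\alpha_M$ lie in the conjugate one. So \eqref{eq:quadrant} yields
\begin{align}\label{eq:sizes}
|z_j|\sim r_j(1+t),\qquad|Z_m|\sim t+r_m,\qquad\kappa_j:=|z_j\alpha_j|\sim\frac{r_j(1+t)}{t+r_j}\lesssim1.
\end{align}
For $\lambda=r_j$ and $g=g^{(j)}$, formula \eqref{eq:haar} gives $b=z_j\alpha_jZ_j^{-1}\epsilon_j$. Thus $r_j|b|\sim1$, which is (ii).

\step{3} The bottom bundles. In the rest of the proof, constants may depend on $p$. We normalize $\lVert g\rVert_{p,\nu}^p=S$. Then
\begin{align*}
\lVert h_j\rVert\lesssim\kappa_j\lVert g_j^w\rVert+r_j^{1/p'}\leqslant\kappa_j+r_j^{1/p'}.
\end{align*}
By \ref{F:paley} and \eqref{eq:sizes}, the operator $H_j:=\sum_{m\leqslant j}Z_m^{-1}\mathsf{D}_m$ has norm $\lesssim(t+r_j)^{-1}$. By \eqref{eq:haar},
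\begin{align}\label{eq:Ejb}
\mathsf{E}_jb=H_jg^b+\sum_{i=1}^MH_{\min(i,j)}h_i.
\end{align}
Taking $j=M$, we find
\begin{align*}
t\lVert b\rVert\lesssim1+\sum_i\frac{t\,r_i(1+t)}{(t+r_i)^2}+\sum_ir_i^{1/p'}\lesssim1.
\end{align*}
Indeed, the middle sum is $\lesssim\sum_i\min(t/r_i,r_i/t)$ if $t\leqslant1$, and it is $\lesssim\sum_i r_i$ if $t\geqslant1$.

\step{4} The other bundles. If $r_j\leqslant t$, then $\kappa_j\,t\lVert\mathsf{E}_jb\rVert\lesssim\kappa_j\lesssim r_j/t+r_j$. If $r_j>t$, then $t<1$ and $\kappa_i\lesssim(r_i/t)^{1/2}$ for all $i$, so that \eqref{eq:Ejb} gives
\begin{align*}
t\lVert\mathsf{E}_jb\rVert\lesssim\frac t{r_j}\Big(1+\sum_{i\geqslant j}\Big(\frac{r_i}t\Big)^{1/2}\Big)+\sum_{i<j}\frac t{r_i}\lesssim\Big(\frac t{r_j}\Big)^{1/2}.
\end{align*}
Altogether, $\sum_j\kappa_j\,t\lVert\mathsf{E}_jb\rVert\lesssim1$. Since $w_j=\alpha_j(g_j^w-h_j)+\alpha_jz_j\mathsf{E}_jb$, we get
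\begin{align*}
t\lVert w_j\rVert\lesssim\lVert g_j^w\rVert+r_j^{1/p'}+\kappa_j\,t\lVert\mathsf{E}_jb\rVert,
\end{align*}
and the right-hand side is bounded in $\ell^p$. Finally $t\lVert v_j\rVert\leqslant t\lVert b\rVert+t\lVert w_j\rVert\lesssim1$, and $\sum r_j<1$. In view of \eqref{eq:norm}, this proves (i).
\end{proof}

\section{Maximal regularity and its failure: proofs of the theorems}\label{sec:proofs}

\subsection{An analytic Stokes semigroup without maximal regularity}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both domains are chains built on the circuits $G_M$ of Section \ref{sec:circuit}. The lengths $L_M$ are chosen in Steps 1 and 3, and depend only on $n$ and $M$. For $\Omega_\infty$ we take $\theta_M=1$. For $\Omega_b$ we take $\theta_M$ so small that the chain is bounded and $\theta_M\leqslant2^{-M-1}$.

\step{1} A resolvent estimate on $\Omega^N$, uniform in $N$. Let $2\leqslant p<+\infty$, $\operatorname{Re}\lambda\geqslant0$, $\lambda\neq0$, and let $u=R(\lambda)f$ on $\Omega^N$. Consider the $M$-th block, and assume first that $\theta_M=1$. An index $M$ on a norm means that it is restricted to this block. We use the notations of Lemma \ref{lem:law}, with $L=L_M$.

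On the legs of $e$ one has $\qq\sim|U_e|$, and on the short cells $\qq\leqslant K|U|$. Together with \eqref{eq:phi}, this gives
\begin{align*}
\cn{\qq}_{p,M}\leqslant(CL^{1/p}+K)\lVert U\rVert_{p,\nu},\qquad\lVert g\rVert_{p,\nu}\leqslant CL^{-1/p}\lVert f\rVert_{\LL^p,M},
\end{align*}
where $C=C(n)$. Proposition \ref{prop:circuit} (i) and \eqref{eq:law} give
\begin{align*}
\lVert U\rVert_{p,\nu}\leqslant\frac{C_p}{|\lambda|}\lVert g\rVert_{p,\nu}+\frac KL\Big(\cn{\mm}_{p,M}+\frac{\lVert f\rVert_{\LL^p,M}}{|\lambda|}\Big).
\end{align*}
Since $p\geqslant2$, there is $K_M\geqslant1$, depending only on $n$ and $M$, such that
\begin{align}\label{eq:block}
\cn{\qq}_{p,M}\leqslant C_p\big(1+K_ML_M^{-1/p}\big)\frac{\lVert f\rVert_{\LL^p,M}}{|\lambda|}+K_ML_M^{-1/2}\cn{\mm}_{p,M}.
\end{align}
This inequality is invariant under the scaling $x\mapsto\theta x$, $\lambda\mapsto\theta^{-2}\lambda$, $f\mapsto\theta^{-2}f$. It therefore holds for any $\theta_M$.

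We require that $L_M\geqslant K_M^M$ and $K_ML_M^{-1/2}\leqslant1/(2C_0)$, where $C_0$ is the constant of Proposition \ref{prop:SV}. The first condition makes $\sup_MK_ML_M^{-1/p}$ finite for each $p$. As $\qq=0$ in the connecting pipes, taking the $\ell^p$ norm of \eqref{eq:block} over $M$ gives
\begin{align*}
\cn{\qq}_p\leqslant C_p|\lambda|^{-1}\lVert f\rVert_{\LL^p}+\frac1{2C_0}\cn{\mm}_p.
\end{align*}
We insert this in Proposition \ref{prop:SV} and absorb $\cn{\mm}_p$, which is a finite sum. By \eqref{eq:local},
\begin{align}\label{eq:resolvent}
\lVert\lambda R(\lambda)f\rVert_{\LL^p}\leqslant C_p\lVert f\rVert_{\LL^p},\qquad f\in\LL^2\cap\LL^p,
\end{align}
with $C_p$ independent of $N$ and $\lambda$. By the symmetry of $R(\lambda)$, the same estimate holds for $1<p<2$.

\step{2} Proof of (i) and (ii). We extend functions on $\Omega^N$ by zero. The spaces $\VV(\Omega^N)$ increase, and their union is dense in $\VV(\Omega)$. By C\'ea's lemma, the solutions of \eqref{eq:weak} on $\Omega^N$ converge in $\mathrm{H}^1$ to the solution on $\Omega$. Fatou's lemma then gives \eqref{eq:resolvent} on $\Omega$.

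As $\lambda\to+\infty$, $\lambda R(\lambda)f$ tends to $\PP f$ in $\LL^2$. Hence $\PP$ extends to a bounded projection $\PP_p$ on $\LL^p(\Omega)$, whose transpose is $\PP_{p'}$. In the same way, the projections $\PP^N$ of the domains $\Omega^N$ are uniformly bounded on $\LL^p$. For $f\in\LL^2\cap\LL^p$, the fields $\PP^Nf$ converge to $\PP f$ in $\LL^2$, hence weakly in $\LL^p$, and they belong to $\LL^p_\sigma(\Omega)$ by \ref{F:smooth}. Since $\PP_p$ fixes $\mathrm{C}^\infty_{c,\sigma}$, its range is exactly $\LL^p_\sigma(\Omega)$. Its kernel is the annihilator of $\LL^{p'}_\sigma(\Omega)$, which is $\mathrm{G}^p(\Omega)$ by de Rham's theorem. This proves (i).

By \eqref{eq:resolvent}, the operators $R(\lambda)=\PP R(\lambda)$ extend to a pseudo-resolvent on $\LL^p_\sigma(\Omega)$. For $\phi\in\mathrm{C}^\infty_{c,\sigma}$, the field $\lambda R(\lambda)\phi-\phi=R(\lambda)\Delta\phi$ tends to $0$ in $\LL^p$ as $\lambda\to+\infty$. So $\lambda R(\lambda)$ tends strongly to the identity, and $R(\lambda)=(\lambda+A_p)^{-1}$ for a closed densely defined operator $A_p$. The bound \eqref{eq:resolvent} on the right half-plane implies that $-A_p$ generates a bounded analytic semigroup \cite[Section 3.7]{ABHN}. It is consistent with $e^{-tA}$, because the resolvents are. This proves (ii).

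\step{3} Failure of $\mathcal{R}$-boundedness. Consider the $M$-th block, rescaled so that $\theta_M=1$. For $1\leqslant j\leqslant M$, let $f_j:=g^{(j)}_e\xi$ on the legs of each edge $e$, and $f_j:=0$ elsewhere. Since $\int\varphi_a=1$, the force associated with $f_j$ in Lemma \ref{lem:law} is exactly $g^{(j)}$. The fields $f_j$ have modulus $1$ on disjoint sets, each of volume $SL_M$. Hence
\begin{align*}
\Big\lVert\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\rVert_{\LL^p}=(MSL_M)^{1/p}.
\end{align*}
Let $u_j:=r_jR(r_j)f_j$. By \eqref{eq:law2} and Proposition \ref{prop:circuit} (ii), we may take $L_M$ so large that the mean of $u_j\cdot\xi$ over each cross-section of each bottom leg has modulus at least $c_0/2$, for all $j\leqslant M$. By Minkowski's inequality, the mean of $(\sum|u_j|^2)^{1/2}$ over such a cross-section is at least $c_0M^{1/2}/2$. The bottom legs have total volume $SL_M$, so that
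\begin{align*}
\Big\lVert\Big(\sum_j|u_j|^2\Big)^{1/2}\Big\rVert_{\LL^p}\geqslant\frac{c_0}2M^{1/2}(SL_M)^{1/p}.
\end{align*}
After scaling back, the constant in \eqref{eq:square} for the operators $\lambda R(\lambda)$, $\lambda\in\{\theta_M^{-2}r_j\}_{j\leqslant M}$, is at least $\frac{c_0}2M^{1/2-1/p}$. It is unbounded in $M$ when $p>2$. The same is true when $p<2$, because these operators are symmetric and $\LL^p(\ell^2)$ is the dual of $\LL^{p'}(\ell^2)$.

Since $R(\lambda)=(\lambda+A_p)^{-1}\PP_p$ and $\PP_p$ is bounded, the set $\{\lambda(\lambda+A_p)^{-1}\}_{\lambda>0}$ is not $\mathcal{R}$-bounded for $p\neq2$. On $\Omega_b$, all the values of $\lambda$ used above are at least $4$. The remaining assertions of the theorem follow from \ref{F:weis}.
\end{proof}

\subsection{A uniformly smooth domain without \texorpdfstring{$\LL^p$}{Lp}-Stokes semigroup}\label{sec:nosg}

\begin{proof}[Proof of Theorem \ref{thm:nosg}]
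Let $G'_N$ have two vertices, joined by $N+1$ edges of radius $1$ with the same orientation. One edge $e_0$ has length $1$, and the other $N$ edges have length $N$. We take the chain built on these circuits, with all scales equal to $1$ and lengths $L_N$ chosen below.

Fix a nonzero radial function $h\in\mathrm{C}^\infty_c(B_1)$ of mean zero, with $h\geqslant0$ on $B_{1/2}$ and $h\leqslant0$ outside. Write $h=\dv H$, with $H\in\mathrm{C}^\infty_c(B_1,\R^{n-1})$. For $\lambda>0$ the function $\varphi_1$ is radial and strictly decreasing, so that $\gamma:=\int h\varphi_1>0$.

On a leg with axial variable $z\in(0,l)$, consider the field $\chi(z)h\,\xi-\chi'(z)H$. Here $\chi\in\mathrm{C}_c^\infty(0,l)$ equals $1$ on $[1,l-1]$, and $|\chi|+|\chi'|\lesssim1$. This field belongs to $\mathrm{C}^\infty_{c,\sigma}$. Placed on both legs of an edge $e$, it gives $g_e=\gamma+O(1/L_N)$ in Lemma \ref{lem:law}.

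First let $f$ be the sum of these fields over the $N$ long edges of the $N$-th block. Then $\lVert f\rVert_{\LL^p}\lesssim(N^2L_N)^{1/p}$. For $g_e=\gamma$ on these edges and $g_{e_0}=0$, the law \eqref{eq:ohm} and the balance of fluxes give $\delta=N\gamma/2$ and $|U_{e_0}|=Ny_1\gamma/2$.

Next let $f$ be the field placed on $e_0$ only. Then $\lVert f\rVert_{\LL^p}\lesssim L_N^{1/p}$. For $g_{e_0}=\gamma$ and $g_e=0$ on the long edges, we find $\delta=\gamma/2$ and $|U_e|=y_1\gamma/(2N)$ on every long edge.

By \eqref{eq:law2}, we can choose $L_N$ so large that the true mean velocities of $R(\lambda)f$ are at least half of these values, for all $\lambda\in[1/N,N]$. The quotient $\lVert R(\lambda)f\rVert_{\LL^p}/\lVert f\rVert_{\LL^p}$ is then $\gtrsim y_1\gamma N^{1-2/p}$ in the first case, and $\gtrsim y_1\gamma N^{2/p-1}$ in the second one. For fixed $\lambda>0$ and $p\neq2$, one of these two bounds tends to infinity with $N$.

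Finally, a $\mathrm{C}_0$-semigroup on $\LL^p_\sigma$ extending $e^{-tA}$ would have a bounded Laplace transform for large $\lambda$, which we have just excluded.
\end{proof}

\subsection{Xie's inequality}\label{sec:xie}

\begin{proof}[Proof of Theorem \ref{thm:xie}]
Let $n=3$, $a=2^k$ and $L=a^4$. We take for $\Omega$ a single rectangular loop with four elbows of scale $a$. Its two short sides consist of a fixed number of straight cells of radius $a$. Each long side consists of a straight pipe of radius $a$ and length $L$, followed by $k$ reducers down to radius $1$, one straight cell, and $k$ reducers back to radius $a$.

Lemma \ref{lem:carrier} with $\lambda=0$ gives a field $\Psi\in\VV(\Omega)$ with flux $1$ around the loop, such that
\begin{align*}
\lVert\nabla\Psi\rVert_{\LL^2}^2\lesssim\sum_\omega\rho_\omega^{-3}\lesssim\frac La\,a^{-3}+\sum_{i\geqslant0}8^{-i}\lesssim1.
\end{align*}
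Let $f:=\xi$ on one of the two pipes of length $L$, and $f:=0$ elsewhere. For all $v\in\VV(\Omega)$, the integral $\int f\cdot v$ is $L$ times the flux of $v$.

Let $u:=A^{-1}\PP f$, and let $Q$ be its flux. Then $\lVert\nabla u\rVert_{\LL^2}^2=LQ$ and $\lVert Au\rVert_{\LL^2}\leqslant\lVert f\rVert_{\LL^2}\lesssim aL^{1/2}$. Moreover $L=\int\nabla u:\nabla\Psi\lesssim(LQ)^{1/2}$, so that $Q\gtrsim L$. The whole flux passes through a disc of radius $1$, hence $\lVert u\rVert_{\LL^\infty}\gtrsim Q$. Consequently
\begin{align*}
\frac{\lVert u\rVert_{\LL^\infty}^2}{\lVert\nabla u\rVert_{\LL^2}\lVert Au\rVert_{\LL^2}}\gtrsim\frac{Q^{3/2}}{aL}\gtrsim\frac{L^{1/2}}a=a,
\end{align*}
and $a$ is arbitrarily large.
\end{proof}

\appendix

\section{Appendix: The local \texorpdfstring{$\LL^p$}{Lp} estimate}\label{app}

We prove \eqref{eq:local} by a localization argument of the kind used in \cite{FKS}. Fix a cell $\omega$. By scaling we may assume that $\rho_\omega=1$.

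For $0<t\leqslant1/4$, let $\omega_t$ be the union of $\omega$, of its mouths, and of the points of the neighboring collars at distance less than $t$ from these mouths. Let $O$ be a smooth bounded domain obtained by closing the ends of $\omega_{1/4}$. Up to rigid motions there are five such configurations. Let $\pi$ be the pressure associated with $u$, normalized to have mean zero on $\omega$. We set
\begin{align*}
X&:=\lVert f\rVert_{\LL^p(\omega_{1/4})}+(1+|\lambda|)\max_{d(\omega,\omega')\leqslant1}\mm(\omega'),\\
N_r(t)&:=(1+|\lambda|)\lVert u\rVert_{\LL^r(\omega_t)}+\lVert\nabla^2u\rVert_{\LL^r(\omega_t)}+\lVert\nabla\pi\rVert_{\LL^r(\omega_t)}.
\end{align*}

Let $0<t'<t\leqslant1/4$. Let $\chi$ be a smooth cut-off function equal to $1$ on $\omega_{t'}$ and to $0$ near the ends of $\omega_t$. The function $\nabla\chi\cdot u=\dv(\chi u)$ has mean zero on $\omega_t$ and vanishes on $\partial\omega_t$. Let $b:=\mathcal{B}(\nabla\chi\cdot u)$, where $\mathcal{B}$ is the operator of \ref{F:bog} on $\omega_t$. Then $v:=\chi u-b$ belongs to $\VV(O)$ and solves
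\begin{align}\label{eq:cutoff}
\lambda v-\Delta v+\nabla(\chi\pi)=\chi f-2(\nabla\chi\cdot\nabla)u-(\Delta\chi)u+\pi\nabla\chi-(\lambda-\Delta)b.
\end{align}

\step{1} The case $r=2$. By \ref{F:bog} and the equation, $\lVert\pi\rVert_{\LL^2}\lesssim\lVert f\rVert_{\LL^2}+|\lambda|\lVert u\rVert_{\LL^2}+\lVert\nabla u\rVert_{\LL^2}\lesssim X$ on $\omega_t$. Also $|\lambda|\lVert b\rVert_{\LL^2}+\lVert b\rVert_{\mathrm{H}^2}\lesssim X$. So the right-hand side of \eqref{eq:cutoff} is bounded by $CX$ in $\LL^2$. Since $u=v+b$ on $\omega_{t'}$, \ref{F:smooth} gives $N_2(t')\lesssim_{t,t'}X$.

\step{2} Gain of integrability. Let $2\leqslant r<\tilde r\leqslant p$, with $1/r-1/\tilde r\leqslant1/(2n)$. Sobolev's embedding on $\omega_t$ bounds $\lVert u\rVert_{\mathrm{W}^{1,\tilde r}}$ and $\lVert\pi\rVert_{\LL^{\tilde r}}$ by a multiple of $N_r(t)$. By \ref{F:bog}, the same holds for $\lVert b\rVert_{\mathrm{W}^{2,\tilde r}}$, and for
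\begin{align*}
|\lambda|\lVert b\rVert_{\LL^{\tilde r}}\lesssim_{r,t}|\lambda|\lVert b\rVert_{\mathrm{W}^{1,r}}\lesssim_{r,t,t'}|\lambda|\lVert u\rVert_{\LL^r(\omega_t)}.
\end{align*}
Thus \eqref{eq:cutoff} and \ref{F:smooth} give $N_{\tilde r}(t')\lesssim_{r,\tilde r,t,t'}X+N_r(t)$.

After finitely many steps we obtain $(1+|\lambda|)\lVert u\rVert_{\LL^p(\omega)}\lesssim_pX$. For a cell of any scale, this implies
\begin{align*}
\lVert u\rVert_{\LL^p(\omega)}^p\lesssim_p\sum_{d(\omega,\omega')\leqslant1}\Big(|\lambda|^{-p}\lVert f\rVert^p_{\LL^p(\omega')}+|\omega'|\,\mm(\omega')^p\Big).
\end{align*}
Summing over the cells proves \eqref{eq:local}.\qed

\end{document}
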